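\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathrsfs,enumerate,fullpage}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Pone}{\mathbb P^1}
\newcommand{\Prob}{\mathbf P}
\newcommand{\m}{\mathsf m}
\newcommand{\dd}{\mathsf d}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\osc}{\operatorname{osc}}

\title{Measure rigidity for pairs of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a rigidity theorem of Rudolph--Johnson type for rational maps on the Riemann sphere. Let $f$ and $g$ be rational maps of degree at least $2$, where $f$ is not a power, Chebyshev or Latt\`es map, and let $\mu$ and $\nu$ be arbitrary ergodic measures of positive entropy for $f$ and $g$. Suppose that a local biholomorphism carries a piece of $\mu$ to a measure which is not singular with respect to $\nu$. Then either its graph lies in an algebraic curve which is preperiodic under some $f^a\times g^b$, or $\mu$ is absolutely continuous with respect to area, or with respect to length on a real algebraic curve. Nothing is assumed about the Julia sets or the critical orbits.

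The proof counts the jets of the transfer maps obtained by magnifying the biholomorphism with both dynamics. If the conditional measures of $\mu$ have no translation symmetry, there are subexponentially many such jets. If the biholomorphism does not respect the measures of maximal entropy, there are exponentially many.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Measures shared by two dynamical systems}
Unrelated expanding maps are expected to have very few invariant measures in common. The model problem is the $\times2,\times3$ question, which grew out of Furstenberg's work \cite{Fur67}. Rudolph \cite{Rud90} and Johnson \cite{Joh92} answered it for measures of positive entropy. Hochman \cite{Hoc12} later showed that their theorem reflects a local phenomenon: there are strong constraints on any smooth map which carries a piece of one such measure to a piece of another.

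For rational maps, the known results concern the measure of maximal entropy, or assume that the Julia sets correspond. Dujardin \cite{Duj26} recently used the rigidity theory of random dynamics \cite{BRH17,Rod24} to describe the automorphisms which preserve a positive entropy measure of a non-conservative polynomial automorphism of $\C^2$. He points out there that no analogue is known for rational maps in one variable.

In this paper we prove such an analogue, in a local form which requires only that two measures are not mutually singular.

\subsection{Statement of results}
For a rational map $f$ of degree $d_f\geq2$, let $J(f)$ be its Julia set and $\mu_f$ its measure of maximal entropy. We call $f$ \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to a signed Chebyshev polynomial. We call a measure \emph{smooth} if it is absolutely continuous with respect to area, or with respect to length on a (possibly reducible) real algebraic curve.

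\begin{thm}\label{thm:main}
Let $f,g$ be rational maps of degree at least $2$, with $f$ non-exceptional. Let $\mu$ and $\nu$ be ergodic invariant probability measures of positive entropy for $f$ and $g$, respectively. Let $\sigma\colon U\to\sigma(U)$ be a biholomorphism between domains of $\Pone$ such that $\sigma_*(\mu|_U)$ and $\nu$ are not mutually singular. Then at least one of the following holds.
\begin{enumerate}
\item[(A)] The graph of $\sigma$ lies in an irreducible algebraic curve which is preperiodic under $f^a\times g^b$ for some $a,b\geq1$. Moreover, $\sigma^*\mu_g$ is a constant multiple of $\mu_f|_U$.
\item[(B)] The measure $\mu$ is smooth.
\end{enumerate}
\end{thm}

The case of globally defined maps gives the following statement.

\begin{cor}\label{cor:main}
Let $f$ be non-exceptional, and let $\mu$ be an ergodic measure of positive entropy for $f$ which is not smooth.
\begin{enumerate}
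\item If $g$ is a rational map of degree at least $2$ and $\mu_g\neq\mu_f$, then $\mu$ is singular with respect to every ergodic measure of positive entropy for $g$.
\item If $R$ is a non-constant rational map and $R_*\mu$ is not singular with respect to $\mu$, then $R^*\mu_f=(\deg R)\mu_f$. In particular, every rational map of degree at least $2$ which preserves $\mu$ has the same measure of maximal entropy as $f$.
\end{enumerate}
\end{cor}

Alternative (B), the positivity of entropy and the assumption on $f$ are all necessary; see Section \ref{sec:examples}.

\subsection{Rigidity of Julia sets and of their measures}
Levin and Przytycki \cite{LP97} described the non-exceptional pairs with $\mu_f=\mu_g$, using Levin's finiteness theorem for local symmetries \cite{Lev90}. Corollary \ref{cor:main} reduces the case of an arbitrary non-smooth ergodic measure of positive entropy to their theorem.

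The local problem was studied by Dujardin, Favre and Gauthier \cite{DFG23}. The closest earlier result is due to Ji and Xie \cite{JX23}. They obtain (A) for non-atomic ergodic measures with positive exponent, assuming that $\sigma$ makes the two measures equivalent and also maps $J(f)\cap U$ onto $J(g)\cap\sigma(U)$. When the Julia sets are smooth, they assume in addition that $\sigma^*\mu_g$ is proportional to $\mu_f$. These assumptions make all magnifications of $\sigma$ into symmetries of one fixed set or measure, so that Levin's theorem applies.

In Theorem \ref{thm:main}, the correspondence between the Julia sets is part of the conclusion. The difficulty is that the conditional measures of $\mu$ along different inverse orbits may be mutually singular. The magnifications of $\sigma$ then have no evident common invariant.

Our starting point is the method of Bianchi and He \cite{BH26}. They compare two rational maps through normalized transfer maps along typical inverse orbits, and show that a local graph charged by a joining is algebraic because many inverse branches merge onto it. Here no joining is given, and no limiting graph is known to carry mass. We use the same objects, and obtain the merging by a counting argument.

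\subsection{Strategy of the proof}
We magnify $\sigma$ to transfer maps $\Phi=g^m\circ\sigma\circ f^{-n}$, with $n$ and $m$ chosen so that $|\Phi'|$ is of order one. Their limits are linear in the linearizing coordinates of the two inverse orbits. The main case is the one in which the conditional measures of $\mu$ on unstable leaves have no translation symmetry.

\smallskip
\noindent\textbf{Few jets.}
At most scales, a typical transfer map sends the blow-up of $\mu$ to the blow-up of $\nu$. Two such maps cannot separate at such a scale without creating a translation symmetry. Hence the transfer maps have subexponentially many values at a given point and, by interpolation, subexponentially many jets. The use of blow-ups follows \cite{Hoc12,HS15}.

\smallskip
\noindent\textbf{Many jets.}
The graph of a limit map lies on an entire curve. By Levin's theorem and the five islands theorem, a transcendental curve of this kind can arise from only boundedly many inverse orbits. Its jets therefore record the past, which has positive entropy. This step uses the Riemann surface of Inou \cite{Ino11}, replaces a theorem of Eremenko \cite{Ere90} by a non-autonomous argument, and counts in the spirit of \cite{FH09}. It follows that the limit maps are algebraic. Finally, if a transfer map were close to an algebraic limit without being equal to it, the difference would record the past in the same way.

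\smallskip
When the conditional measures do have a translation symmetry, we apply the second count to the Schwarz functions of the resulting analytic arcs. This gives (B).

\subsection{Organization of the paper}
Sections \ref{sec:leaf} and \ref{sec:transfer} introduce leafwise measures and transfer maps. Section \ref{sec:few} gives the upper bound on the number of jets, and Sections \ref{sec:curves} and \ref{sec:many} give the lower bound. Sections \ref{sec:rigid} and \ref{sec:smooth} treat the two cases of Theorem \ref{thm:main}, whose proof is completed in Section \ref{sec:proof}. Section \ref{sec:examples} contains examples and questions.

\section{Poincar\'e maps and leafwise measures}\label{sec:leaf}
This section recalls the ergodic theory that we need and compares the blow-ups of $\mu$ with those of its conditional measures.

Logarithms, entropies and exponents are in base $2$. We use the affine coordinate on $\C\subset\Pone$, and $\|\cdot\|$ denotes spherical norms of derivatives. A \emph{square of level $k$} is a dyadic square of side $2^{-k}$. We write $J^ju(x)=(u(x),u'(x),\ldots,u^{(j)}(x))\in\C^{j+1}$. A function of $s\geq0$ tends to zero \emph{in density} if, for every $\eta>0$, it exceeds $\eta$ only on a set of density zero. The letter $C$ denotes constants which may change from line to line.

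\subsection{Inverse orbits}
Let $h>0$ be the entropy of $\mu$. Then $\mu$ is non-atomic and has Lyapunov exponent $\chi>0$. Set $\delta:=h/\chi$. Let $(\hat X,\hat f,\hat\mu)$ be the natural extension, with points $\hx=(x_n)_{n\in\mathbb Z}$. Denote by $f^{-n}_{\hx}$ the inverse branch sending $x_0$ to $x_{-n}$, and by $\hat\mu^x$ the conditional measure of $\hat\mu$ given $x_0=x$.

We discard an invariant null set, so that all orbits avoid $\infty$ and the critical points. The following facts are standard; see \cite{Led84,Man88,Dob12}, \cite[Chapter 11]{PU10}, \cite{QXZ09} and \cite[Section 4]{LM97}.

\begin{enumerate}[(P1)]
\item There are compact sets $K\subset\hat X$, of measure arbitrarily close to $1$, and constants $C,r_0>0$ depending on $K$, with the following property. For $\hx\in K$ we have $|x_0|\leq C$, and every $f^{-n}_{\hx}$ is univalent on $B(x_0,r_0)$ and satisfies $\|Df^{-n}_{\hx}\|\leq C2^{-n\chi/2}$ there.

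\item There is a measurable family of \emph{Poincar\'e maps} $\psi_{\hx}\colon\C\to\Pone$ such that
$$
\psi_{\hx}(0)=x_0,\qquad \psi_{\hx}'(0)=1,\qquad
f(\psi_{\hx}(\zeta))=\psi_{\hat f\hx}(f'(x_0)\zeta).
$$
We write $\psi_{\hx}^{-1}$ for the local inverse at $x_0$.

\item There is a measurable partition of $\hat X$ into \emph{plaques}. Each plaque lies in a local unstable manifold, that is, in the set of inverse orbits given by one sequence of inverse branches on one disc. Almost every point is interior to its plaque in this manifold. Let $\mu_W=\mu_{\hx}$ be the projection to $\Pone$ of the conditional measure on the plaque $W\ni\hx$.

There are Radon measures $\m_{\hx}$ on $\C$, defined up to a constant and with $0$ in their support, such that $\m_{\hat f\hx}\propto f'(x_0)_*\m_{\hx}$ and $\psi_{\hx}$ maps $\m_{\hx}$ near $0$ to a multiple of $\mu_{\hx}$. For two points of one plaque, the pairs $(\psi,\m)$ differ by an affine change of $\zeta$.

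\item Almost surely, $\mu$ and $\mu_{\hx}$ both have local dimension $\delta$ at $x_0$. If $\delta=2$, then $\mu$ is absolutely continuous with respect to area.

\item Almost surely, $-\frac1n\log\hat\mu^{x_0}\{\hx':x'_{-n}=x_{-n}\}\to h$.
\end{enumerate}

A \emph{Pesin set} is a set as in (P1) on which $\psi_{\hx}$ and $\m_{\hx}$ depend continuously on $\hx$. By Lusin's theorem, there are Pesin sets of measure arbitrarily close to $1$. We use the same notation for the natural extension $(\hat Y,\hat g,\hat\nu)$, whose points are denoted by $\hy$.

\begin{lem}\label{lem:dich}
One of the following holds.
\begin{enumerate}
\item[(R)] For almost every $\hx$, no non-zero translation maps $\m_{\hx}$ to a multiple of itself.
\item[(T)] For almost every $\hx$, the measure $\m_{\hx}$ is invariant under the translations along a real line.
\end{enumerate}
\end{lem}

\begin{proof}
The vectors $v$ whose translation multiplies $\m_{\hx}$ by some constant $c(v)$ form a closed subgroup $P_{\hx}\subset\C$, and $P_{\hat f\hx}=f'(x_0)P_{\hx}$. By Poincar\'e recurrence and $\chi>0$, no positive finite measurable function satisfies $u\circ\hat f=|f'|^{\pm1}u$ almost everywhere.

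Apply this to the length of the shortest non-zero vector of $P_{\hx}$. By ergodicity, either $P_{\hx}$ is almost surely trivial or it almost surely contains a line. In the second case, apply it to the norm of the linear form $\log c$ on the identity component of $P_{\hx}$. This form must vanish.
\end{proof}

\subsection{Blow-ups}
Let $\mathcal M$ be the space of Radon measures on $\C$ for which the function $\phi_0(u):=\max(0,1-|u|)$ has integral $1$. Fix a metric $\dd$ for the vague topology.

For a measure $\alpha$ and a point $x$ in its support, let $\alpha^{x,s}\in\mathcal M$ be the normalized image of $\alpha$ under $u\mapsto2^s(u-x)$. If $0$ is in the support of $\alpha$ and $b\in\C^*$, let $b\cdot\alpha\in\mathcal M$ be its normalized image under $u\mapsto bu$. This operation is continuous at every such pair $(b,\alpha)$. We set $\m^s_{\hx}:=2^s\cdot\m_{\hx}$.

\begin{lem}\label{lem:tight}
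Let $X_0\subset\hat X$ have full measure and let $\kappa>0$. There is a compact rotation-invariant set $\mathcal K\subset\{b\cdot\m_{\hx}:b\in\C^*,\ \hx\in X_0\}$ such that, for almost every $\hx$, the set $\{s:\m^s_{\hx}\notin\mathcal K\}$ has upper density less than $\kappa$.
\end{lem}

\begin{proof}
Let $K\subset X_0$ be a Pesin set. Let $n(s)$ be the first $n$ such that $Df^n(x_0)$, as a map from the Euclidean to the spherical metric, has norm at least $2^s$. Then $n(s)\sim s/\chi$, and for large $s$ each value of $n(s)$ is taken on an interval of length at most $\log\|Df\|_\infty$.

If $\hat f^{n(s)}\hx\in K$, then $\m^s_{\hx}=b\cdot\m_{\hat f^{n(s)}\hx}$ with $b$ in a fixed compact annulus. By Birkhoff's theorem, the remaining $s$ have upper density at most $\hat\mu(\hat X\setminus K)\log\|Df\|_\infty/\chi$.
\end{proof}

\begin{lem}\label{lem:link}
For almost every $\hx$, we have $\dd(\mu^{x_0,s},\m^s_{\hx})\to0$ in density.
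\end{lem}

\begin{proof}
By Lemma \ref{lem:tight} and $\psi'_{\hx}(0)=1$, it suffices to compare $\mu^{x_0,s}$ with $\mu_{\hx}^{x_0,s}$. For this proof, translate the dyadic grid so that, for almost every $x_0$, the position of $x_0$ in the square $D_k$ of level $k$ containing it is equidistributed as $k\to\infty$. Almost every translation has this property. The distance from $x_0$ to $\partial D_k$ is then $2^{-k-o(k)}$. By (P4), both $\mu(D_k)$ and $\mu_{\hx}(D_k)$ are $2^{-\delta k+o(k)}$. Hence their ratio $R_k:=\mu_{\hx}(D_k)/\mu(D_k)$ is $2^{o(k)}$.

Fix $M\geq1$. Let $(p_i)$ and $(q_i)$ be the relative masses, for $\mu_{\hx}$ and $\mu$, of the squares of level $k+M$ in $D_k$, and set $A_k:=\sum_i\sqrt{p_iq_i}\leq1$. On a fixed plaque, and along each arithmetic progression of step $M$, the sequence $R_k^{-1/2}\prod_{l<k}A_l^{-1}$ is a non-negative martingale. It is therefore almost surely bounded. This gives $\sum_{l<k}(1-A_l)=o(k)$, so that $\sum_i|p_i-q_i|\to0$ in density.

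Now fix $\eps>0$ and a continuous function $\phi$ with compact support. Choose $M_1$, and then $\kappa>0$, such that the following hold for all $k$ outside a set of upper density $\eps$ and all $s\in[k+M_1,k+M_1+1]$:
\begin{itemize}
\item the functions $\phi(2^s(\cdot-x_0))$ and $\phi_0(2^s(\cdot-x_0))$ are supported in $D_k$;
\item $\mu_{\hx}(D_{k+M_1+3})\geq\kappa\,\mu_{\hx}(D_k)$.
\end{itemize}
The first choice is possible by equidistribution, and the second because $\mu_{\hx}(D_k)=2^{-\delta k+o(k)}$. The second property shows that the rescaled $\phi_0$ has $\mu_{\hx}$-integral at least $\frac\kappa2\mu_{\hx}(D_k)$. For $M$ large, both rescaled functions are as close as we wish to constants on the squares of level $k+M$. The previous paragraph then shows that $\int\phi\,d\mu^{x_0,s}$ and $\int\phi\,d\mu_{\hx}^{x_0,s}$ differ by less than $\eps$ outside a set of upper density $\eps$.
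\end{proof}

\section{Transfer maps and their limits}\label{sec:transfer}
In this section we construct the transfer maps and a stationary law for their limits. After shrinking $U$, we may assume that $U$ and $\sigma(U)$ are bounded in $\C$ and that $\sigma$ is univalent near $\overline U$.

\subsection{Transfer maps}
A \emph{datum} is a triple $z=(\hx,\hy,a)\in\hat X\times\hat Y\times\C^*$. It defines a germ at $x_0$,
$$
H_z(u):=\psi_{\hy}\bigl(a\,\psi_{\hx}^{-1}(u)\bigr).
$$
An \emph{$f$-step} replaces $z$ by $(\hat f\hx,\hy,a/f'(x_0))$, and hence $H_z$ by $H_z\circ f^{-1}$. A \emph{$g$-step} replaces $z$ by $(\hx,\hat g\hy,ag'(y_0))$, and hence $H_z$ by $g\circ H_z$.

Let $\lambda$ be the normalization of the non-zero measure $\min(\mu|_U,\sigma^*\nu)$. On $\Omega:=\hat X\times\hat Y$, set
$$
\Prob:=\int\hat\mu^x\otimes\hat\nu^{\sigma(x)}\,d\lambda(x).
$$
The marginals of $\Prob$ are bounded by multiples of $\hat\mu$ and $\hat\nu$.

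For $\omega=(\hx,\hy)$, let $z_0:=(\hx,\hy,\sigma'(x_0))$. We obtain $z_{t+1}$ from $z_t$ by an $f$-step if $H_{z_t}$ has spherical derivative at least $1$ at its base point, and by a $g$-step otherwise. Write $z_t=(\hx(t),\hy(t),a(t))$, with base points $x(t)$ and $y(t)$. Let $n_t$ and $m_t$ be the numbers of $f$-steps and $g$-steps made before time $t$. The \emph{transfer map} is
$$
\Phi_t:=g^{m_t}\circ\sigma\circ f^{-n_t}_{\hx(t)}.
$$
It satisfies $\Phi_t(x(t))=y(t)$ and $\Phi_t'(x(t))=a(t)$.

For $E\subset\Omega\times\mathbb N$, let $|E|$ be its mass for the product of $\Prob$ with counting measure, and let $E_N:=E\cap\{t\leq N\}$. We call $E$ \emph{$\eps$-large} if, for almost every $\omega$, the set $\{t:(\omega,t)\notin E\}$ has upper density at most $\eps$. Given Pesin sets $K\subset\hat X$ and $K'\subset\hat Y$, set
$$
G(K,K'):=\{(\omega,t):\hx(t)\in K,\ \hy(t)\in K',\ t\geq t_0(\omega)\},
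$$
where $t_0(\omega)$ is a sufficiently large measurable function.

\begin{lem}\label{lem:path}
For every $\eps>0$ there is $\eps'>0$ such that $\{\hx(t)\in X',\ \hy(t)\in Y'\}$ is $\eps$-large whenever $\hat\mu(X'),\hat\nu(Y')>1-\eps'$. Moreover, given $K$ and $K'$, there are $C$ and $r_1<r_0/4$ such that the following hold on $G(K,K')$.
\begin{enumerate}
\item We have $C^{-1}\leq|a(t)|\leq C$. The maps $\Phi_t$ and $H_{z_t}$ are univalent and bounded by $C$ on $B(x(t),r_1)$, and their difference tends to zero uniformly there as $t\to\infty$ with $\omega$ fixed.
\item For fixed $\omega$, at most $C$ times $t$ have $\log\|Df^{n_t}(x_0)\|$ in a given unit interval. In particular, for all $n$ and all Borel sets $A\subset\hat X$,
\begin{equation}\label{eq:mass}
|\{(\omega,t)\in G(K,K'):n_t=n,\ \hx(t)\in A\}|\leq C\hat\mu(A).
\end{equation}
\item Fix $n_t$, the plaque of $\hx(t)$, and a square of diameter less than $r_1/4$ containing $x(t)$. Then $m_t$ takes at most $C$ values, and $m_t$ determines $\Phi_t$ on the square.
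\end{enumerate}
\end{lem}

\begin{proof}
Set $S_n:=\log\|Df^n(x_0)\|$ and $S'_m:=\log\|D(g^m\circ\sigma)(x_0)\|$. Both sequences tend to infinity, and their increments are at most some $C_0$. An $f$-step is made exactly when $S'_{m_t}\geq S_{n_t}$. Hence both kinds of steps occur infinitely often, and once both have occurred,
\begin{equation}\label{eq:max}
S'_{m_t}\leq C_0+\max_{i\leq n_t}S_i,\qquad S_{n_t}\leq C_0+\max_{i\leq m_t}S'_i.
\end{equation}
By (P1), if $\hat f^n\hx\in K$, then
\begin{equation}\label{eq:pliss}
S_n\geq S_i+(n-i)\chi/2-C\qquad\text{for all }i\leq n,
\end{equation}
and likewise for $g$.

Consider a maximal run of $g$-steps, made with $n$ fixed and starting at $m=m_1$. During the run, $S'_m<S_n\leq C_0+\max_{i\leq m_1}S'_i$. By \eqref{eq:pliss} for $g$, at most $R=R(K')$ of these steps start from a point of $K'$. By Birkhoff's theorem, the times with $\hx(t)\notin X'$ therefore have upper density at most
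$$
\hat\nu(\hat Y\setminus K')+(R+1)\,\hat\mu(\hat X\setminus X').
$$
Choosing first $K'$ and then $\eps'$, and arguing symmetrically for $Y'$, we get the first assertion.

The bounds on $a(t)$ follow from \eqref{eq:max} and \eqref{eq:pliss}, and (2) follows from them and \eqref{eq:pliss}. With $A:=(f^{n_t})'(x_0)$, $B:=(g^{m_t})'(y_0)$ and $\theta:=\psi_{\hy}^{-1}\circ\sigma\circ\psi_{\hx}$, we have
$$
\Phi_t(u)=\psi_{\hy(t)}\bigl(B\,\theta(A^{-1}\psi^{-1}_{\hx(t)}(u))\bigr).
$$
Since $B\theta(\zeta/A)=a(t)\zeta+o(1)$ locally uniformly, this gives (1).

In (3), the inverse branch of $f^{n_t}$ is the same for all the pairs considered. Two of the transfer maps thus satisfy $\widetilde\Phi=g^l\circ\Phi$ with $l\geq0$. By Koebe's theorem, both have derivative of order one on the square. Then \eqref{eq:pliss} for $g$ bounds $l$.
\end{proof}

\begin{lem}\label{lem:match}
For $\Prob$-almost every $\omega$, we have $\dd(\m^s_{\hy},\sigma'(x_0)\cdot\m^s_{\hx})\to0$ in density.
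\end{lem}

\begin{proof}
By the Besicovitch differentiation theorem, for $\lambda$-almost every $x$ there is $c>0$ such that $|\sigma^*\nu-c\mu|(B(x,r))=o(\mu(B(x,r)))$. Hence, if $s_i\to\infty$ and $\mu^{x,s_i}$ converges to a measure $\alpha$ with $0$ in its support, then $\nu^{\sigma(x),s_i}\to\sigma'(x)\cdot\alpha$. We conclude by Lemma \ref{lem:tight} and by Lemma \ref{lem:link}, applied to both $\mu$ and $\nu$.
\end{proof}

\subsection{A stationary limit}
Let $\Xi$ be the space of pairs $\xi$ consisting of a datum $z$ and a two-sided sequence of symbols $f,g$. We write $H_\xi:=H_z$. Let $T\colon\Xi\to\Xi$ perform the step indicated by the symbol in position $0$, and then shift the sequence. A $T$-invariant probability measure is \emph{admissible} if its marginals on $\hat X$ and $\hat Y$ are absolutely continuous with respect to $\hat\mu$ and $\hat\nu$.

For an admissible measure, $a$ is recurrent while the derivatives of $f^n$ and $g^m$ tend to infinity. Hence both kinds of steps occur infinitely often along almost every orbit. By Birkhoff's theorem, both have positive frequency, forwards and backwards.

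Each $\omega$ defines an orbit of $T$, once we complete its sequence of steps arbitrarily in negative positions. Let $\rho_N$ be the law of the point of this orbit at a time chosen uniformly in $[1,N]$. By Lemma \ref{lem:path}, the $\rho_N$ are tight, and every limit has absolutely continuous marginals. The map $T$ is continuous almost everywhere for such a limit, which is therefore admissible. We fix a sequence $N_i\to\infty$ along which the $\rho_N$ converge to a measure $\rho_\infty$.

\section{Transfer maps have few jets}\label{sec:few}
Throughout this section we assume (R). The main result is the following bound.

\begin{prop}\label{prop:few}
Let $j\geq1$ and $\gamma,\eps>0$. There is an $\eps$-large set $G$, contained in some $G(K,K')$, with the following property. For every large $k$, there is $P^k\subset G$ such that $|P^k_N|\leq N/k^2$ for all $N\geq1$ and, for every square $Q$ of level $k$, the set
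$$
\{J^j\Phi_t(x(t)):(\omega,t)\in G\setminus P^k,\ x(t)\in Q\}
$$
is covered by $2^{\gamma k}$ balls of radius $2^{-k}$.
\end{prop}

We first count values, and then pass to jets by interpolation.

\begin{lem}\label{lem:values}
Let $\gamma,\eps>0$. There is an $\eps$-large set $G$, contained in some $G(K,K')$, such that for every square $q$ of sufficiently large level $L$, the set $\{y(t):(\omega,t)\in G,\ x(t)\in q\}$ is covered by $2^{\gamma L}$ sets of diameter $2^{-L}$.
\end{lem}

\begin{proof}
Choose $K,K'$ so that $G(K,K')$ is $\eps/2$-large, and let $C$ be as in Lemma \ref{lem:path}. Let $\kappa>0$ be small in terms of $\gamma$. Take $\mathcal K$ from Lemma \ref{lem:tight}, consisting of measures with the property in (R). Given $\eta>0$, call a scale $s$ \emph{good} for $(x,y,a)$ if there is $\alpha\in\mathcal K$ with
$$
\dd(\mu^{x,s},\alpha)<\eta\qquad\text{and}\qquad\dd(\nu^{y,s},a\cdot\alpha)<\eta.
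$$

\smallskip
\noindent\emph{Separation.}
Suppose that $s$ is good for $(x,y,a)$ and for $(\tilde x,\tilde y,\tilde a)$, where $C^{-1}\leq|a|\leq C$, $|a-\tilde a|<\eta$ and $|x-\tilde x|<\eta2^{-s}$. We claim that, if $\eta$ is small enough, then
\begin{equation}\label{eq:sep}
2^s|y-\tilde y|\notin[1/2,2].
\end{equation}
Otherwise, let $\eta\to0$ and pass to a limit. The blow-ups of $\mu$ at $x$ and $\tilde x$ have the same limit $\alpha\in\mathcal K$. Hence the blow-ups of $\nu$ at $y$ and $\tilde y$ both tend to $a\cdot\alpha$. But these two blow-ups differ, up to a constant factor, by the translation by $2^s(y-\tilde y)$. Thus a non-zero translation maps $a\cdot\alpha$ to a multiple of itself, contrary to (R). We fix such an $\eta$.

\smallskip
\noindent\emph{Most scales are good.}
By Lemmas \ref{lem:tight} and \ref{lem:link} and Egorov's theorem, we may restrict $\hx(t)$ and $\hy(t)$ to sets of measure close to $1$ so that the following holds for all $L\geq L_0$. Outside a subset of $[0,L]$ of measure $3\kappa L$, we have
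$$
\m^s_{\hx(t)}\in\mathcal K,\qquad \dd(\mu^{x(t),s},\m^s_{\hx(t)})<\eta,\qquad \dd(\nu^{y(t),s},\m^s_{\hy(t)})<\eta/2.
$$
Put $A:=(f^{n_t})'(x_0)$, $s_t:=\log|A|$ and $b:=A/|A|$. By (P3),
$$
\m^s_{\hx(t)}=b\cdot\m^{s+s_t}_{\hx},\qquad
\m^s_{\hy(t)}=\frac{b\,a(t)}{\sigma'(x_0)}\cdot\m^{s+s_t}_{\hy}.
$$
By Lemma \ref{lem:match}, there is a set $B_\omega\subset\R_+$ of density zero such that $\dd(\m^s_{\hy(t)},a(t)\cdot\m^s_{\hx(t)})<\eta/2$ whenever $\m^s_{\hx(t)}\in\mathcal K$ and $s+s_t\notin B_\omega$.

By the Hardy--Littlewood maximal inequality, the integers $i$ such that $B_\omega\cap[i,i+L]$ has measure greater than $\kappa L$ for some $L\geq1$ have density zero. By Lemma \ref{lem:path}(2), so do the times $t$ for which $\lfloor s_t\rfloor$ is such an integer. We remove these times and obtain an $\eps$-large set $G$. On $G$, for all $L\geq L_0$, the scales in $[0,L]$ which are not good for $(x(t),y(t),a(t))$ have measure at most $5\kappa L$.

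\smallskip
\noindent\emph{Counting.}
Call an integer $i<L$ \emph{bad} for $(\omega,t)$ if good scales fill at most half of $[i,i+1]$. There are at most $10\kappa L$ bad integers. Divide the pairs with $x(t)\in q$ into classes, according to their set of bad integers and to the value of $a(t)$ up to an error less than $\eta$. If $\kappa$ is small and $L$ is large, there are at most $2^{\gamma L/2}$ classes.

Fix a class. If $i<L-\log(8/\eta)$ is not bad, any two members of the class share a good scale in $[i,i+1]$. By \eqref{eq:sep}, a set of values $y(t)$ of diameter at most $2^{-i}$ then has diameter at most $2^{-i-1}$. For any other $i$, such a set is covered by $100$ sets of diameter $2^{-i-1}$. The values in the class are therefore covered by $C\cdot100^{10\kappa L+\log(8/\eta)}\leq2^{\gamma L/2}$ sets of diameter $2^{-L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
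Let $\eps_1>0$ be small in terms of $j$, $\gamma$ and $\delta$. Take $G$ from Lemma \ref{lem:values}, with parameters $\eps_1$ and $\eps/2$. By (P4), we may shrink it to an $\eps$-large set on which, for all $r$ below a fixed radius,
\begin{equation}\label{eq:dim}
\mu(B(x(t),r))\quad\text{and}\quad\mu_{\hx(t)}(B(x(t),r))\quad\text{both lie in }[r^{\delta+\eps_1},r^{\delta-\eps_1}].
\end{equation}
Put $L:=(j+2)k$. Call a square \emph{occupied} if it contains $x(t)$ for some $(\omega,t)\in G$. By \eqref{eq:dim}, there are at most $C2^{(\delta+\eps_1)k}$ occupied squares of level $k$. Moreover, for $k\leq k'\leq L$, a disc of radius $2^{1-k'}$ meets at most
\begin{equation}\label{eq:occ}
C2^{\delta(L-k')+2\eps_1L}
\end{equation}
occupied squares of level $L$.

The \emph{label} of $(\omega,t)\in G$ is $(n_t,m_t,W,Q)$, where $W$ is the plaque of $\hx(t)$ and $Q$ is the square of level $k$ containing $x(t)$. The label determines $\Phi_t$ on $Q$. Call a label \emph{poor} if the points $x(t)$ with this label meet fewer than $M:=2^{\delta(L-k)-3\eps_1L}$ squares of level $L$. Let $P^k$ be the set of pairs with a poor label.

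Fix $n$ and $W$. By Lemma \ref{lem:path}(3) and \eqref{eq:dim}, the squares of level $L$ met by the poor labels have total $\mu_W$-measure at most
$$
C2^{(\delta+\eps_1)k}\cdot M\cdot2^{-(\delta-\eps_1)L}\leq C2^{-\eps_1k}.
$$
By \eqref{eq:mass}, it follows that $|P^k_N|\leq N/k^2$ for large $k$.

Now fix $Q$ and set $k':=k+6\eps_1L/\delta$. A \emph{table} consists of $j+1$ occupied squares of level $L$ in $Q$, at mutual distance at least $2^{-k'}$, and, for each of them, one of the $2^{\eps_1L}$ sets given by Lemma \ref{lem:values}. By \eqref{eq:occ}, there are at most $(C2^{\delta(L-k)+3\eps_1L})^{j+1}$ tables. A label \emph{realizes} a table if each of the $j+1$ squares contains a point $x(t)$ with this label such that $y(t)$ is in the chosen set. By \eqref{eq:occ}, a disc of radius $2^{1-k'}$ meets $o(M)$ occupied squares. Hence a label which is not poor realizes at least $(M/2)^{j+1}$ tables.

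Suppose that two labels realize the same table, and let $\Delta$ be the difference of their transfer maps. It is holomorphic and bounded on a disc of fixed size around $Q$, and it is $O(2^{-L})$ at the centres of the $j+1$ squares. Its divided difference of order $i\leq j$ at these points is thus $O(2^{-L+jk'})$, which is $O(2^{-k})$ if $\eps_1$ is small. This divided difference equals $\Delta^{(i)}/i!+O(2^{-k})$ on $Q$. Hence $J^j\Delta=O(2^{-k})$ on $Q$.

Consequently, labels whose jets at the centre of $Q$ are more than $C2^{-k}$ apart realize disjoint sets of tables. A family of such labels, none of them poor, has at most $C2^{6\eps_1(j+1)L}$ elements. This proves the proposition.
\end{proof}

\section{Entire curves and algebraization}\label{sec:curves}
In this section we show that a limit germ either respects the measures of maximal entropy or determines its past up to finitely many choices. We do not assume (R).

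\subsection{Finiteness of symmetries}
A holomorphic map $\tau$ on a disc $D$ meeting $J(f)$ is \emph{balanced} if $\tau^*\mu_g=c\mu_f|_D$ for some $c>0$. We use two known results for non-exceptional $f$.
\begin{enumerate}[(L1)]
\item Levin's theorem \cite[Theorem 1]{Lev90}, in the form given in \cite[Section 3]{JX23}. Let $\tau_i\to\id$ be univalent maps on a disc meeting $J(f)$, with each $\tau_i^*\mu_f$ proportional to $\mu_f$. Then $\tau_i=\id$ for large $i$.
\item The holomorphic rigidity theorem of \cite{JX23}, applied to $\mu_f$ and $\mu_g$. The graph of a univalent balanced map lies in an irreducible algebraic curve which is preperiodic under some $f^a\times g^b$.
\end{enumerate}

\begin{lem}\label{lem:levin}
Let $f$ be non-exceptional. For a given disc $D$ and a given $C$, there are only finitely many balanced maps on $D$ with $C^{-1}\leq c\leq C$.
\end{lem}

\begin{proof}
Let $\mathsf G$ be the homogeneous Green function of $g$ on $\C^2\setminus\{0\}$, and let $u$ be a continuous potential of $\mu_f$ on $D$. A balanced map has a lift $\tilde\tau$ to $\C^2\setminus\{0\}$ with $\mathsf G\circ\tilde\tau=cu$. Since $\mathsf G$ differs from the logarithm of the norm by a bounded function, the family is normal. Its limits are balanced, and hence non-constant. If $\tau_i\to\tau$, apply (L1) to $\tau^{-1}\circ\tau_i$ near a point of $J(f)$ where $\tau'\neq0$. This gives $\tau_i=\tau$ for large $i$.
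\end{proof}

\begin{lem}\label{lem:islands}
Let $f$ be non-exceptional. There is $N_f$ with the following property. Let $u_1,\ldots,u_N$ be distinct meromorphic functions on a punctured disc, with an essential singularity at the puncture. If $f^n\circ u_1=\cdots=f^n\circ u_N$ for some $n$, then $N\leq N_f$.
\end{lem}

\begin{proof}
Fix five discs with disjoint closures, each meeting $J(f)$. By the Ahlfors five islands theorem for an isolated essential singularity (see \cite{Ber98}), $u_1$ has an inverse branch on one of them. The maps $\tau_i:=u_i\circ u_1^{-1}$ are distinct and satisfy $f^n\circ\tau_i=f^n$, so that $\tau_i^*\mu_f=\mu_f$. Lemma \ref{lem:levin}, with $g=f$, bounds their number.
\end{proof}

\begin{cor}\label{cor:psi}
If $f$ is non-exceptional, at most $N_f$ distinct inverse orbits have the same Poincar\'e map.
\end{cor}

\begin{proof}
We have $\psi_{\hx}=f^n\circ u$, where $u(\zeta):=\psi_{\hat f^{-n}\hx}(\zeta/(f^n)'(x_{-n}))$ satisfies $u(0)=x_{-n}$. As this holds for every $n$, the map $\psi_{\hx}$ is transcendental. Apply Lemma \ref{lem:islands} at infinity, with $n$ so large that the points $x_{-n}$ are distinct.
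\end{proof}

\subsection{The curve of a datum}
Let $\mathscr S$ be the set of irreducible germs of analytic curves in $\Pone\times\Pone$. Local normalizations make $\mathscr S$ a disconnected Riemann surface, with a holomorphic map $(p,q)$ to $\Pone\times\Pone$. Every non-constant holomorphic map from a connected Riemann surface to $\Pone\times\Pone$ lifts uniquely to $\mathscr S$. The finite map $f^n\times g^m$ induces a holomorphic self-map of $\mathscr S$ whose fibres have bounded cardinality.

Let $S_z$ be the component containing the graph of the germ $H_z$, and let $p_z,q_z$ be the restrictions of $p,q$ to it. The entire curve $\zeta\mapsto(\psi_{\hx}(\zeta),\psi_{\hy}(a\zeta))$ lifts to $S_z$. Hence $S_z$ is a compact surface $\overline S_z$ with at most two points removed. By Picard's theorem, the maps induced by $f^n\times g^m$ between such components extend to the compactifications.

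The degree of $p_z$ is infinite exactly when $p_z$ has an essential singularity, and likewise for $q_z$. Finiteness of either degree is preserved by both kinds of steps. These degrees are measurable functions of $z$. Indeed, $\deg p_z$ is the supremum of the number of regular points of $\psi_{\hx}$ with one common value of $\psi_{\hx}(\zeta)$ and distinct values of $\psi_{\hy}(a\zeta)$.

\begin{lem}\label{lem:pasts}
Let $f$ be non-exceptional and suppose that $\deg p_z=\infty$. Let $S_1,\ldots,S_r$ be distinct components of the form $S_{z'}$ which $f^n\times\id$ maps to $S_z$, and let $\pi_i\colon\overline S_i\to\overline S_z$ be the induced maps. Then $\sum_i\deg\pi_i\leq N_f$. In particular, the data with germ $H_z$ involve at most $N_f$ inverse orbits $\hx$.
\end{lem}

\begin{proof}
Over a small punctured disc around an essential singularity of $p_z$, the maps $\pi_i$ form an unramified covering. It becomes trivial over a finite cover of the punctured disc. Let $b_1,\ldots,b_N$ be its sections there, where $N=\sum_i\deg\pi_i$. The functions $q\circ b_l$ coincide, and so do the functions $f^n\circ p\circ b_l$. By uniqueness of lifts, the functions $p\circ b_l$ are distinct. Lemma \ref{lem:islands} gives $N\leq N_f$.

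For the last assertion, undo $n$ $f$-steps in each datum with germ $H_z$. Distinct points $x_{-n}$ give distinct points of $\mathscr S$ over the same point of $S_z$.
\end{proof}

If both degrees are finite, then $S_z$ normalizes an algebraic curve. In this case let $u_z$ be a continuous function on $\overline S_z$ with
$$
dd^cu_z=\frac{p_z^*\mu_f}{\deg p_z}-\frac{q_z^*\mu_g}{\deg q_z}.
$$
The oscillation $\osc u_z$ is a Borel function of the curve. Suppose that $f^n\times g^m$ induces $\pi\colon\overline S_z\to\overline S_{z'}$. Since $f^*\mu_f=d_f\mu_f$ and $g^*\mu_g=d_g\mu_g$, the function $u_{z'}\circ\pi-(\deg\pi)u_z$ is constant. Hence
\begin{equation}\label{eq:osc}
\osc u_{z'}=(\deg\pi)\osc u_z,\qquad \deg\pi=d_f^n\,\frac{\deg p_z}{\deg p_{z'}}.
\end{equation}
The same formulas hold for any irreducible algebraic curve dominating both factors.

\begin{prop}\label{prop:alg}
Let $f$ and $g$ be non-exceptional, and let $\rho$ be admissible. For $\rho$-almost every point, with datum $z$, one of the following holds.
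\begin{enumerate}
\item $\deg p_z=\deg q_z=\infty$.
\item The curve $S_z$ is algebraic and $u_z$ is constant. In particular, $H_z$ is balanced on every disc around $x_0$ on which it is defined.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that both degrees are finite. By recurrence, the forward orbit contains data $z'$, with $n\to\infty$, for which $\deg p_{z'}$ and $\osc u_{z'}$ stay bounded. Then \eqref{eq:osc} gives $\osc u_z=0$.

By symmetry, it remains to exclude $\deg q_z<\deg p_z=\infty$. By recurrence, the forward orbit contains data $z'$, with $m\to\infty$, for which $\deg q_{z'}\leq D$. Let $z''$ be obtained from $z$ by making only the $m$ $g$-steps. The map $S_{z''}\to S_{z'}$ is induced by $f^n\times\id$, and so has degree at most $N_f$ by Lemma \ref{lem:pasts}. Thus $\deg q_{z''}\leq N_fD$.

The map $\pi\colon S_z\to S_{z''}$ satisfies $p_z=p_{z''}\circ\pi$ and $g^m\circ q_z=q_{z''}\circ\pi$. Hence $p_z$ takes at most $N_fD$ values on each fibre of $g^m\circ q_z$. Choose a disc in $S_z$ which meets $q_z^{-1}(J(g))$ and on which $p_z$ is injective. The number of points of this disc in the fibre over a fixed generic point tends to infinity with $m$. This is a contradiction.
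\end{proof}

\section{Germs which determine their past have many jets}\label{sec:many}
We now turn the finiteness statements of Section \ref{sec:curves} into exponential estimates.

\begin{prop}\label{prop:many}
Let $f$ be non-exceptional and let $\eps>0$.
\begin{enumerate}
\item There are $j\geq1$, $c>0$ and a compact set $X_1\subset\hat X$ with $\hat\mu(X_1)>1-\eps$ such that, for all large $k$, all $x$ and all balls $B\subset\C^{j+1}$ of radius $2^{-k}$,
$$
\hat\mu^x\{\hx\in X_1:J^j\psi_{\hx}^{-1}(x)\in B\}\leq2^{-ck}.
$$
\item Suppose that $g$ is also non-exceptional. Let $\rho$ be admissible, and let $\Xi_\infty$ be the set where both degrees are infinite. There are $j\geq1$, $c>0$ and a compact set $\Xi_1\subset\Xi_\infty$ with $\rho(\Xi_\infty\setminus\Xi_1)<\eps$ such that, for $k$, $x$ and $B$ as above,
$$
\hat\mu^x\{\hx:\hx\text{ occurs in some }\xi\in\Xi_1\text{ with }J^jH_\xi(x)\in B\}\leq2^{-ck}.
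$$
\end{enumerate}
\end{prop}

\begin{proof}
We first prove (2). Set $N_0:=\max(N_f,N_g)$. Choose $\kappa>0$ so that the backward frequency of $f$-steps exceeds $2\kappa$ outside a set of measure $\eps/4$. Choose an integer $R$ so that $N_1:=N_0^2(R+1)$ satisfies $\log N_1\leq\kappa hR/16$. Let $\eps_1>0$ be small in terms of $\kappa h$ and the degrees.

Let $Z\subset\Xi_\infty$ be a compact set of nearly full measure in $\Xi_\infty$, on which $\hx$ and $\hy$ lie in Pesin sets. By (P5) and the theorems of Birkhoff and Egorov, we may choose $Z$ and a compact set $\Xi_1\subset Z$ of the required measure so that the following hold for $\xi\in\Xi_1$ and all $i,n\geq i_0$:
\begin{enumerate}[(a)]
\item at most $\eps_1i$ of the points $T^{-lR}\xi$, $0\leq l<i$, lie outside $Z$;
\item the last $iR$ steps include at least $\kappa iR$ $f$-steps;
\item $\hat\mu^{x_0}\{\hx':x'_{-n}=x_{-n}\}\leq2^{-hn/2}$.
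\end{enumerate}

For points of $Z$ whose base points $(x_0,y_0)$ are close to each other, define the \emph{itinerary of length $l$} to be the triple $(n,f^{-n}_{\hx},g^{-m}_{\hy})$. Here $n$ and $m$ count the $f$-steps and $g$-steps among the last $lR$ steps, and the branches are considered on common discs of radius $r_0/2$. For fixed $l$, the itinerary is locally constant on $Z$.

We claim that there are $j$ and $\eta>0$ with the following property: points of $Z$ whose base points and $j$-jets are within $\eta$ of each other have at most $N_1$ itineraries of length $1$. If not, compactness gives $N_1+1$ points of $Z$ with the same germ and distinct itineraries of length $1$. But $n$ takes at most $R+1$ values, and by Lemma \ref{lem:pasts} and its analogue for $g$, this germ allows at most $N_0$ inverse orbits for each map. This proves the claim.

Fix $x$ and $B$, and consider the points $\xi\in\Xi_1$ with $x_0=x$ and $J^jH_\xi(x)\in B$. Choose $C_1$ with $\|Df\|_\infty^{jR}\leq2^{C_1/2}$, and set $i:=\lfloor k/C_1\rfloor$. Suppose that two of these points have the same itinerary of length $l\leq i$, and that their images under $T^{-lR}$ lie in $Z$. These images have the same base point $x_{-n}$, and germs of the form
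$$
\beta\circ H_\xi\circ f^n,
$$
with one and the same inverse branch $\beta$ of $g^m$. The map $\beta$ is bounded on a disc of fixed size. The map $f^n$ is bounded on a disc of radius $C^{-1}\|Df\|_\infty^{-n}$ around $x_{-n}$. By Cauchy's estimates, the $j$-jets of the two germs differ by at most $C\|Df\|_\infty^{jn}2^{-k}\leq C2^{-k/2}$, which is less than $\eta$ for large $k$.

Divide our points into classes according to the set of $l<i$ with $T^{-lR}\xi\notin Z$. Within a class, an itinerary of length $l$ has at most $N_1$ continuations when $l$ is outside this set, by the claim. It has at most $(d_f+d_g)^R$ continuations otherwise. By (a), the total number of itineraries of length $i$ is at most
$$
\Bigl(\sum_{l\leq\eps_1i}\binom il\Bigr)N_1^i\,(d_f+d_g)^{\eps_1iR}\leq2^{\kappa hiR/4}.
$$
By (b) and (c), the inverse orbits compatible with one of them have $\hat\mu^x$-measure at most $2^{-\kappa hiR/2}$. This proves (2), with any $c<\kappa hR/(4C_1)$.

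The proof of (1) is the same, with $\Xi=\hat X$, $T=\hat f$ and the germs $\psi_{\hx}^{-1}$. All steps are then $f$-steps, and Corollary \ref{cor:psi} replaces Lemma \ref{lem:pasts}. The map $\beta$ is multiplication by $1/(f^n)'(x_{-n})$, which is bounded by (P1).
\end{proof}

\section{Measures without translation symmetry}\label{sec:rigid}
In this section $f$ is non-exceptional and (R) holds. The main result is the following theorem.

\begin{thm}\label{thm:rigid}
The map $\sigma$ is balanced on some disc meeting $J(f)$.
\end{thm}

We first prove the corresponding statement for the limits of the transfer maps.

\begin{lem}\label{lem:limit}
The map $g$ is non-exceptional, and Proposition \ref{prop:alg}(2) holds $\rho_\infty$-almost everywhere.
\end{lem}

\begin{proof}
Given $j,\gamma,\eps$ and a large $k$, take $G$ and $P^k$ from Proposition \ref{prop:few}. Let $\mathcal C$ be the closure of the set of pairs $(x(t),J^j\Phi_t(x(t)))$ with $(\omega,t)\in G\setminus P^k$. Each fibre of $\mathcal C$ over the first coordinate is covered by $4\cdot2^{\gamma k}$ closed balls of radius $2^{-k}$. The germ $H_z$ depends continuously on $z\in K\times K'\times\C^*$. By Lemma \ref{lem:path}(1) and weak convergence,
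\begin{equation}\label{eq:limit}
\rho_\infty\{(x_0,J^jH_z(x_0))\in\mathcal C\}\geq1-\eps-k^{-2}.
\end{equation}

Suppose that $g$ is non-exceptional and $\rho_\infty(\Xi_\infty)>0$. Take $j$, $c$ and a set $\Xi_1$ of positive measure from Proposition \ref{prop:many}(2). Choose $\gamma<c$ and $\eps<\rho_\infty(\Xi_1)/4$. For large $k$, the part of $\Xi_1$ on which the event in \eqref{eq:limit} holds has measure at least $\rho_\infty(\Xi_1)/2$. Its projection to $\hat X$ has $\hat\mu$-measure at most $C2^{(\gamma-c)k}$. As $k\to\infty$, this contradicts the absolute continuity of the marginal.

Suppose now that $g$ is exceptional. Then $g\circ\Theta=\Theta\circ A$, with $A$ affine and $\Theta$ an exponential, trigonometric or elliptic uniformization. We have $\psi_{\hy}(\zeta)=\Theta(w+\zeta/\Theta'(w))$, where $\Theta(w)=y_0$. Since $\psi_{\hx}^{-1}=a^{-1}\psi_{\hy}^{-1}\circ H_z$, the jet $J^j\psi^{-1}_{\hx}(x_0)$ is a locally Lipschitz function of $J^jH_z(x_0)$, away from the finitely many branch values of $\Theta$. Then \eqref{eq:limit} contradicts Proposition \ref{prop:many}(1) in the same way.
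\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Suppose that the conclusion fails. Then no transfer map is balanced near its base point.

\smallskip
\noindent\emph{Step 1: choice of constants.}
Take $X_1$, $j$ and $c$ from Proposition \ref{prop:many}(1), with $\hat\mu(X_1)$ so close to $1$ that $\{\hx(t)\in X_1\}$ is $1/200$-large. Choose $\theta>0$ with $\|Df\|_\infty^{2\theta}\leq2^{1/2}$. Let $4c_1$ be the smaller of the Lyapunov exponents of $\mu$ and $\nu$, and set
$$
c_2:=\tfrac12\min(c_1\theta,1),\qquad\gamma:=cc_2/6.
$$
Proposition \ref{prop:few} gives a $1/100$-large set $G$ on which $\hx(t)\in X_1$ and \eqref{eq:dim} holds with $\eps_1<\delta/2$. From now on, constants may depend on $G$, but not on the large number $L_1$ introduced below.

Let $Q$ range over the finitely many squares, of one fixed level and of diameter less than $r_1/100$, whose closures meet the projection of $K$. Let $D_Q$ be the concentric disc of radius $r_1/8$. Let $\mathcal S_Q$ be the set of univalent balanced maps on $4D_Q$ which are bounded by $C'$ and whose derivative at the centre has modulus in $[1/C',C']$. Here $C'$ is large compared with the constant of Lemma \ref{lem:path}. By Koebe's theorem, the ratios $\tau^*\mu_g/\mu_f$ of these maps are bounded above and below. Hence $\mathcal S_Q$ is finite, by Lemma \ref{lem:levin}.

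\smallskip
\noindent\emph{Step 2: a small non-zero error.}
Let $L_1$ be large, and then let $N=N_i$ be large. By Lemma \ref{lem:limit}, all of $G_N$ except a set of mass $o(N)$ has the following property. For the square $Q\ni x(t)$, there is $\tau\in\mathcal S_Q$ such that
$$
\Delta:=\tau^{-1}\circ\Phi_t-\id
$$
satisfies $|\Delta|\leq2^{-L_1}$ on $D_Q$. Note that $\Delta\not\equiv0$.

Write $\sup_{D_Q/4}|\Delta|=2^{-L_0}$, so that $L_0\geq L_1$. By Jensen's formula, $\Delta$ has at most $CL_0$ zeros in $D_Q/4$. Put $\beta:=4/\delta$. By \eqref{eq:dim}, the points $x(t)$ of a given plaque $W$ within distance $L_0^{-\beta}$ of these zeros have $\mu_W$-measure at most $C/L_1$. By Lemma \ref{lem:path}(3), only boundedly many functions $\Delta$ occur for given $n_t$ and $W$. By \eqref{eq:mass}, we may discard all such pairs at a cost of $CN/L_1$.

For the remaining pairs, set $e:=\Delta(x(t))\neq0$ and $L:=-\log|e|\geq L_0$. The function $\log|\Delta|$ is harmonic and negative on $B(x(t),L^{-\beta})$. Harnack's inequality gives
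\begin{equation}\label{eq:harnack}
|\Delta'/\Delta|\leq CL^{1+\beta}\qquad\text{on }B(x(t),L^{-\beta}/2).
\end{equation}

We also discard $(\omega,t)$ if, for some $t_2$, more than a quarter of the times in $[t,t+t_2]$ lie outside $G$. By the maximal inequality, this costs at most $N/10$. A set of mass at least $N/2$ remains.

Hence there is an integer $b\geq\log L_1-1$ such that the set $E$ of remaining pairs with $2^b\leq L<2^{b+1}$ has mass at least $N/b^2$. Put $\ell:=2^b$, $t_1:=\lfloor\theta\ell\rfloor$, $k:=3\ell$ and
$$
E':=\{(\omega,t+t')\in G\setminus P^k:(\omega,t)\in E,\ t_1\leq t'\leq2t_1\}.
$$
Each pair of $E$ has at least $t_1/2$ such shifts in $G$, and each shifted pair comes from at most $2\min(N,t_1)$ pairs of $E$. Therefore
$$
|E'|\geq\frac{\max(N,t_1)}{4b^2}-\frac{N+2t_1}{k^2}\geq\frac{N+2t_1}{13b^2}.
$$
By \eqref{eq:mass}, the set $A$ of points $\hx(t+t')$ arising from $E'$ satisfies
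\begin{equation}\label{eq:lower}
A\subset X_1,\qquad\hat\mu(A)\geq C^{-1}b^{-2}.
\end{equation}

\smallskip
\noindent\emph{Step 3: the magnified error.}
Consider an element of $E'$. Let $n'$ and $m'$ count the steps of each kind between $t$ and $t+t'$. Set
$$
\hx':=\hx(t+t'),\qquad x':=x(t+t'),\qquad\phi:=f^{-n'}_{\hx'},\qquad\Lambda:=1/\phi'(x').
$$
Since $a(t)$ and $a(t+t')$ are of order one, $|\Lambda|$ is comparable to $|(g^{m'})'(y(t))|$. One of $n',m'$ is at least $t'/2$. By (P1) and the choice of $\theta$,
$$
C^{-1}2^{c_1\theta\ell}\leq|\Lambda|\leq C2^{\ell/2}.
$$
In particular, $2^{-2\ell}\leq|e\Lambda|\leq C2^{-\ell/2}$.

By Koebe's theorem, $\phi$ maps $B(x',r_0/2)$ into $B(x(t),C/|\Lambda|)$. By \eqref{eq:harnack}, we have $\Delta\circ\phi=e\,(1+O(2^{-c_2\ell}))$ there. Differentiating the identity $\psi_{\hx'}^{-1}=\Lambda\,\psi^{-1}_{\hx(t)}\circ\phi$ shows that $V:=1/(\psi_{\hx'}^{-1})'$ satisfies $1/\phi'=\Lambda V(1+O(1/|\Lambda|))$. Thus, on $B(x',r_1)$,
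\begin{equation}\label{eq:error}
\phi^{-1}\circ(\id+\Delta)\circ\phi=\id+e\Lambda\bigl(V+O(2^{-c_2\ell})\bigr).
\end{equation}

Set $\tilde\tau:=g^{m'}\circ\tau\circ\phi$. This map is balanced, and $\Phi_{t+t'}$ is the composition of $\tilde\tau$ with the map \eqref{eq:error}. Hence $\tilde\tau$ is close to $\Phi_{t+t'}$, and it belongs to the finite set $\mathcal S_{Q'}$, where $Q'\ni x'$.

\smallskip
\noindent\emph{Step 4: counting.}
Take two elements of $E'$ with the same $x'$ and the same $\tilde\tau$, whose transfer maps have $j$-jets in one ball of radius $2^{-3\ell}$. The $j$-jets of the corresponding maps \eqref{eq:error} differ by $O(2^{-3\ell})$. Recall that $V(x')=1$ and $|e\Lambda|\geq2^{-2\ell}$. Comparing values shows that the two numbers $e\Lambda$ have ratio $1+O(2^{-c_2\ell})$. Comparing derivatives then shows that the jets $J^jV(x')$ differ by $O(2^{-c_2\ell})$, and hence so do the jets $J^j\psi^{-1}_{\hx'}(x')$.

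By Proposition \ref{prop:few}, for every $x'$ the jets $J^j\psi_{\hx'}^{-1}(x')$ with $\hx'\in A$ are therefore covered by $C2^{3\gamma\ell}$ balls of radius $2^{-c_2\ell}$. Proposition \ref{prop:many}(1) gives
$$
\hat\mu(A)\leq C2^{3\gamma\ell-cc_2\ell}=C2^{-cc_2\ell/2}.
$$
Since $\ell=2^b$, this contradicts \eqref{eq:lower} when $L_1$ is large.
\end{proof}

\section{Measures with translation symmetry}\label{sec:smooth}
We now treat the second case of Lemma \ref{lem:dich}. The map $\sigma$ plays no role here.

\begin{thm}\label{thm:smooth}
If $f$ is non-exceptional and \textup{(T)} holds, then $\mu$ is smooth.
\end{thm}

\begin{proof}
By (P4), we may assume that $\delta<2$. Then the invariant line $\R v$, where $|v|=1$, is unique for almost every $\hx$, and it is equivariant. Let $\Gamma_{\hx}$ be the germ at $x_0$ of the arc $\psi_{\hx}(\R v)$.

Take for $g$ the conjugate map $u\mapsto\overline{f(\bar u)}$, and for $\nu$ the conjugate of $\mu$. The germ of the datum $z(\hx):=(\hx,\overline{\hx},\bar v/v)$ is the Schwarz function of $\Gamma_{\hx}$, that is, $H_{z(\hx)}(u)=\bar u$ on $\Gamma_{\hx}$. An $f$-step followed by a $g$-step sends $z(\hx)$ to $z(\hat f\hx)$. Alternating the two steps thus defines an admissible measure. By ergodicity, one of the alternatives of Proposition \ref{prop:alg} holds almost everywhere.

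Suppose that it is the algebraic one. By Lemma \ref{lem:levin}, the curve $S_{z(\hx)}$ takes countably many values. By recurrence and ergodicity, these values form a single cycle under $f\times g$. Hence almost all the arcs $\Gamma_{\hx}$ lie in one real algebraic curve. By (T), $\mu$ is an average of measures which are absolutely continuous with respect to length on these arcs. So $\mu$ is smooth.

It remains to exclude the other alternative. In that case, Proposition \ref{prop:many}(2) gives $j$, $c$ and a compact set $X_1$ of positive measure such that, for large $k$ and all balls $B$ of radius $2^{-k}$,
\begin{equation}\label{eq:schwarz}
\hat\mu^x\{\hx\in X_1:J^jH_{z(\hx)}(x)\in B\}\leq2^{-ck}.
\end{equation}
Put $\theta:=(2-\delta)/4$ and $\eps:=\theta/(20j)$. We shrink $X_1$, keeping its measure positive, so that the following hold:
\begin{itemize}
\item $X_1$ lies in a Pesin set;
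\item the estimates \eqref{eq:dim} hold at its points, with $\eps$ in place of $\eps_1$;
\item its projection lies in a small disc $D$, and every plaque meeting $X_1$ covers $4D$.
\end{itemize}
Let $L$ be large, and set $k_1:=\theta L$ and $k:=\lfloor k_1/(4j)\rfloor$.

\smallskip
\noindent\emph{Two plaques.}
For a plaque $W$ meeting $X_1$, choose $\hx\in W\cap X_1$ and set $\Pi_W:=\operatorname{Im}(\psi_{\hx}^{-1}/v)$. The arcs $\Gamma$ of the points of $W$ are level curves of $\Pi_W$. By (T), the $2^{-L}$-neighbourhood of the level curve through a point of $W\cap X_1$ has $\mu_W$-measure at least $C^{-1}2^L2^{-(\delta+\eps)L}$. Hence the projection of $W\cap X_1$ lies within $C2^{-L}$ of at most $C2^{(\delta-1+\eps)L}$ level curves.

Given two such plaques $W,W'$, call a square of level $L$ \emph{discordant} if it contains points of $W\cap X_1$ and $W'\cap X_1$ whose Schwarz functions have $j$-jets more than $2^{-k}$ apart. We claim that there are at most $2^{(\delta-5\eps)L}$ discordant squares.

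Let $F(r)$ be the restriction of $\Pi_{W'}$ to one of the chosen level curves of $\Pi_W$, parametrized by the real part of $\psi^{-1}_{\hx}/v$. The derivatives of $F$ up to order $j+1$ are uniformly bounded. The $j$-jets of the two level curves through a point, and hence those of their Schwarz functions, differ by $O(\max_{1\leq i\leq j}|F^{(i)}|)$. So this maximum is at least $2^{-k}/C$ near a discordant square. We distinguish two cases.

Consider first the squares near which $|F'|\geq2^{-k_1}$. Cut the parameter interval into $C2^{k_1}$ pieces on which $F'$ varies by at most $2^{-k_1-1}$. Each relevant piece contributes at most $C2^{k_1}$ squares close to a given level curve of $\Pi_{W'}$. Summing over pairs of level curves gives at most
$$
C2^{2(\delta-1+\eps)L+2k_1}=C2^{(\delta-2\theta+2\eps)L}
$$
squares.

Near the other discordant squares, $|F'|<2^{-k_1}$ and $|F^{(i)}|\geq2^{-k}/C$ for some $2\leq i\leq j$. Cut the parameter interval into $C2^k$ pieces, so short that the latter bound persists on each piece up to a factor $2$. By van der Corput's sublevel estimate, the set $\{|F'|\leq2^{1-k_1}\}$ has length at most $C2^{(k-k_1)/j}$ in each relevant piece. Summing over the level curves of $\Pi_W$ gives at most
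$$
C2^{(\delta-1+\eps)L}\cdot2^{L+2k-k_1/j}\leq C2^{(\delta+\eps-\theta/(2j))L}
$$
squares. The claim follows from the choice of $\eps$.

\smallskip
\noindent\emph{Conclusion.}
For a square $q$ of level $L$, let $\alpha_q$ be the restriction of $\hat\mu$ to $X_1\cap\{x_0\in q\}$, and let $|\alpha_q|$ be its mass. Set
$$
\mathbf Q:=\sum_q\frac{\alpha_q\otimes\alpha_q}{|\alpha_q|},
$$
where the sum is over the squares with $|\alpha_q|\geq2^{-(\delta+2\eps)L}$. At most $C2^{(\delta+\eps)L}$ squares meet the projection of $X_1$. Hence the mass of $\mathbf Q$ tends to $\hat\mu(X_1)>0$ as $L\to\infty$.

By \eqref{eq:schwarz}, the pairs whose jets are within $2^{-k}$ of each other have $\mathbf Q$-mass at most $C2^{-ck}\sum_q\mu(q)\leq C2^{-ck}$. For the other pairs, disintegrate both factors along plaques. By the claim and \eqref{eq:dim}, their mass is at most
$$
2^{(\delta+2\eps)L}\cdot C2^{-2(\delta-\eps)L}\cdot2^{(\delta-5\eps)L}=C2^{-\eps L}.
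$$
Both bounds tend to zero, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Lemma \ref{lem:dich}. In case (T), Theorem \ref{thm:smooth} gives (B). In case (R), Theorem \ref{thm:rigid} shows that $\sigma$ is balanced on a disc meeting $J(f)$. By (L2), its graph over this disc lies in an irreducible curve which is preperiodic under some $f^a\times g^b$. Since $U$ is connected, so does the whole graph.

The forward orbit of this curve is finite. Hence \eqref{eq:osc} shows that $p^*\mu_f/\deg p=q^*\mu_g/\deg q$ on its normalization. In particular, $\sigma^*\mu_g$ is a constant multiple of $\mu_f|_U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), suppose that some such measure $\nu$ is not singular with respect to $\mu$. Apply Theorem \ref{thm:main} with $\sigma=\id$ on $U=\Pone$. This gives $\mu_g=\mu_f$.

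For (2), since $\mu$ is non-atomic, there is a disc $U$ on which $R$ is injective and $R_*(\mu|_U)$ is not singular with respect to $\mu$. Apply Theorem \ref{thm:main} with $g=f$, $\nu=\mu$ and $\sigma=R|_U$. The resulting curve is the graph of $R$, and the last paragraph of the preceding proof gives $R^*\mu_f=(\deg R)\mu_f$. If $\deg R\geq2$, then $\mu_R$ is the only non-atomic probability measure with this property.
\end{proof}

\section{Examples and further questions}\label{sec:examples}

\subsection{The hypotheses are necessary}
Let $f(u)=u(2u-1)/(2-u)$ and $g(u)=u^3$. The map $f$ is not exceptional, since it has an attracting fixed point with non-zero multiplier. Both maps are Blaschke products fixing $0$, so arc length on the unit circle is an ergodic measure of positive entropy for each. A preperiodic curve as in (A) would force $2^a=3^b$. Hence alternative (B) cannot be omitted.

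Both maps also fix the point $1$. The Dirac mass at this point shows that some positivity of entropy is needed.

Finally, let $f=g$ be the Latt\`es map induced by multiplication by $3$ on $\C/\mathbb Z[i]$. Let $\mu=\nu$ be the image of the product of horizontal Lebesgue measure with the vertical middle-third Cantor measure. This measure is ergodic, has positive entropy and is not smooth. It is locally preserved by the maps induced by horizontal translations, and an irrational translation does not satisfy (A). So $f$ cannot be allowed to be exceptional.

\subsection{Questions}
In case (B), our theorem gives no relation between the two maps, and the first example shows that none need exist. It would be interesting to describe the pairs of rational maps which preserve the same measure absolutely continuous with respect to area.

Non-atomic measures of entropy zero lie outside the scope of our method, since both counts of jets depend on the positivity of entropy. For such measures, the analogue of Corollary \ref{cor:main}(2) is a non-linear counterpart of Furstenberg's question.

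\end{document}
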